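\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{An Elementary Analysis of Online Spectral Hypergraph Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
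Soma, Tung, and Yoshida showed that an $(\eps,\delta)$-spectral sparsifier of a hypergraph can be computed online in $O(n^2)$ space, with $O(\eps^{-2} n \log n \log r \log(1+\eps W/\delta n))$ hyperedges. Here $n$ is the number of vertices, $r$ is the rank, and $W$ is the total weight.
Their algorithm solves a convex program for each hyperedge, and their analysis rests on Talagrand's generic chaining and on Lee's estimate of a chaining functional.
We give a short, self-contained proof that needs none of these.
The algorithm makes one greedy rank-one update per hyperedge, and the probabilistic tools are the inequalities of Jensen, Cauchy--Schwarz, and Markov.
The proof also removes the factor $\log r$.
\end{abstract}

\section{Introduction}
\emph{Spectral sparsification}, introduced by Spielman and Teng~\cite{ST11}, replaces a graph by a sparse reweighted subgraph with almost the same Laplacian quadratic form.
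Soma and Yoshida~\cite{SY19} carried the notion over to a weighted hypergraph $H=(V,E,w)$ on $n$ vertices, where the role of the quadratic form is played by the \emph{energy}
\[
  Q_H(z) := \sum_{e\in E} w(e) \max_{u,v\in e} (z(u)-z(v))^2 \qquad (z \in \R^V).
\]
A reweighted subhypergraph $\tilde H$ is an \emph{$(\eps,\delta)$-spectral sparsifier} of $H$ if
\[
  \abs{Q_{\tilde H}(z) - Q_H(z)} \le \eps Q_H(z) + \delta \norm{z}_2^2 \qquad \forall z\in\R^V,
\]
and an \emph{$\eps$-spectral sparsifier} if this holds with $\delta=0$.
After a series of improvements~\cite{SY19,BST19,KKTY21}, Lee~\cite{Lee23} and Jambulapati, Liu, and Sidford~\cite{JLS23} obtained $\eps$-spectral sparsifiers with $O(\eps^{-2}n\log n\log r)$ hyperedges, where the \emph{rank} $r\ge2$ is the largest size of a hyperedge.

In the \emph{online} setting, the weighted hyperedges are revealed one at a time, and each must be kept or discarded for good before the next one is seen.
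Soma, Tung, and Yoshida~\cite{STY23} solved this problem with $O(n^2)$ working memory, losing only a factor $\log(1+\eps W/\delta n)$ in the size, where $W$ is the total weight.
The hard step of their proof is imported. It is a bound on a $\gamma_2$-functional~\cite[Corollary~2.13]{Lee23}, itself proved with growth functionals and dual Sudakov minoration, which is then fed into a tail bound for generic chaining~\cite[Theorem~2.2.27]{Tal14}.
This raises the question of whether the theorem has a short proof from first principles.

\subsection{Our Contribution}
We give such a proof, for a stronger statement.

\begin{theorem}[Main]\label{thm:main}
  Let $n\ge2$, $\eps\in(0,1)$, and $\delta>0$. There is an online algorithm with the following guarantees on every hypergraph stream $H$ with $n$ vertices and total weight $W$:
  \begin{itemize}
    \item It uses $O(n^2)$ words of working memory.
    \item With probability at least $1-1/n$, its output is an $(\eps,\delta)$-spectral sparsifier of $H$ whose number of hyperedges is
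    \[
      O\left(\frac{n\log n}{\eps^2}\cdot\log\left(1+\frac{\eps W}{\delta n}\right)\right).
    \]
  \end{itemize}
\end{theorem}

The main theorem of~\cite{STY23} is this statement with an extra factor $\log r$ in the size.
Our analysis also applies to the algorithm of that paper (Remark~\ref{rem:original}), and it gives purely multiplicative guarantees as well.

\begin{corollary}[$\eps$-spectral sparsifier]\label{cor:eps}
  If a lower bound $W_{\min}>0$ on the weights is known, an $\eps$-spectral sparsifier with $O(\eps^{-2}n\log n\log(1+nW/W_{\min}))$ hyperedges can be found online with probability at least $1-1/n$.
  Offline, every hypergraph has an $\eps$-spectral sparsifier with $O(\eps^{-2}n\log n)$ hyperedges.
\end{corollary}

\subsection{Our Techniques}
The algorithm maintains an ordinary graph. Each arriving hyperedge adds a single edge to this graph, between its two vertices of largest effective resistance, and is sampled in proportion to its weight times that resistance.
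The sample size is then bounded by the log-determinant argument of Cohen, Musco, and Pachocki~\cite{CMP20}.

For correctness, symmetrization leaves us with a sum $\sum_i\sigma_i f_i(x)$ with random signs $\sigma_i$, where each $f_i$ is a maximum of squared linear forms in at most $n^2$ fixed directions.
Suppose that many sign vectors $\sigma$ have a point $X(\sigma)$ at which the sum is large.
We partition these sign vectors so as to minimize
\[
  (\text{information about $\sigma$ revealed by its cell}) \;+\; t\cdot(\text{variance of $X$ within the cell}),
\]
and refine the partition in the same way as $t$ grows geometrically. Two observations finish the proof.
\begin{itemize}
  \item Splitting a cell by a hyperplane cannot improve the objective. This says that $X$ is subgaussian on each cell, so no covering numbers have to be estimated.
  \item By convexity, the variance of $f_i(X)$ is controlled at \emph{every} scale by \emph{one} direction, the one that attains the maximum in $f_i(X)$. We can therefore sum over the scales before taking a union bound over the directions. Each of these two steps costs $\log n$, and the costs add instead of multiplying.
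\end{itemize}

\subsection{Related Work}
Sampling by effective resistances is due to Spielman and Srivastava~\cite{SS11}, and the use of an auxiliary graph for hypergraphs comes from~\cite{BST19,KKTY21,Lee23,JLS23}.
We take the ridge term and the determinant potential from~\cite{CMP20,STY23}.
Online algorithms with other trade-offs between size, memory, and time appear in~\cite{KLP25,CWXZ25}; their analyses use the chaining bounds of~\cite{Lee23,JLS23}.

The closest work is a preprint of Liu and Zhang~\cite{LZ26}, which states the rank-free bounds, both offline and online, and emphasizes the common set of $n^2$ directions.
Besides generic chaining, its proof invokes without derivation the estimate $\gamma_2(B_2^d,\norm{\cdot})\lesssim\E\norm{g}$ for every seminorm, where $g$ is a standard Gaussian vector (Theorem~3 and Lemma~7 there).
That estimate fails for the $\ell_\infty$ norm, as we show in Appendix~\ref{app:example}.
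Theorem~\ref{thm:main} and Corollary~\ref{cor:eps} confirm these two bounds by a different argument.

Our proof is still a multiscale argument, and several of its ingredients have precedents.
Measuring the levels of a chain by information is an idea of Asadi, Abbe, and Verd\'u~\cite{AAV18}.
Van Handel~\cite{vH18} builds chains from penalized minimization problems, and Liu~\cite{Liu25} bounds a penalized rate--distortion integral by a variance.
Paying entropy to obtain well-behaved pieces is familiar from regularity lemmas~\cite{Tao06} and from Eldan's measure decompositions~\cite{Eld20}.
The symmetrization is that of Vapnik and Chervonenkis~\cite{VC71}, and bounding a variance through the maximizing linear form is a standard device~\cite[Chapter~3]{BLM13}.
No result of these papers is used below.

\section{Preliminaries}

\subsection{Notations}
Logarithms are natural unless a base is shown, $y_+ := \max(y,0)$, and $\lesssim$ hides an absolute constant.
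We identify $\R^V$ with $\R^n$ and put $b_{uv}:=\chi_u-\chi_v$, where $\chi_u$ is the standard unit vector of $u$.
For a positive definite matrix $L$, we call $R_L(u,v):=b_{uv}^\top L^{-1}b_{uv}$ the \emph{resistance} between $u$ and $v$. It does not increase when a positive semidefinite matrix is added to $L$.

\subsection{Hypergraphs}
The stream consists of hyperedges $e_1,\dots,e_m\subseteq V$, each of size at least two, with weights $w_1,\dots,w_m>0$.
As in~\cite{STY23}, the stream is fixed in advance, a real number occupies $O(1)$ words, and the output is not counted as working memory.
With $\eta:=\delta/\eps$, let
\[
  Q_e(z):=\max_{u,v\in e}\ip{b_{uv},z}^2, \qquad Q_H^\eta(z):=Q_H(z)+\eta\norm{z}_2^2 .
\]
Thus $\tilde H$ is an $(\eps,\delta)$-spectral sparsifier exactly when $\abs{Q_{\tilde H}(z)-Q_H(z)}\le\eps$ for all $z$ with $Q_H^\eta(z)=1$.

\subsection{Concentration Inequalities}
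We need two standard facts, and include their proofs.

\begin{proposition}[Level-1 inequality]\label{prop:level1}
  The mean $\mu$ of a nonempty set $S\subseteq\{\pm1\}^k$ satisfies $\norm{\mu}_2^2\le2\log(2^k/\abs{S})$.
\end{proposition}
\begin{proof}
  By Jensen's inequality,
  $e^{\norm{\mu}_2^2}\le\frac1{\abs S}\sum_{\sigma\in S}e^{\ip{\sigma,\mu}}\le\frac{2^k}{\abs S}\prod_i\cosh\mu_i\le\frac{2^k}{\abs S}e^{\norm{\mu}_2^2/2}$.
\end{proof}

\begin{proposition}[Chernoff bound]\label{prop:chernoff}
  A sum $N$ of independent Bernoulli variables satisfies $N\le2\E N+2\log(2n)$ with probability at least $1-1/(2n)$.
\end{proposition}
\begin{proof}
  We have $\E 2^N\le e^{\E N}$. Apply Markov's inequality to $2^N$ and use $4>e$.
\end{proof}

\section{Algorithm Description}
In Algorithm~\ref{alg:main}, $C$ is a large absolute constant. The value $C=10^7$ suffices; we have not tried to optimize it.

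\begin{algorithm}[ht]\caption{Greedy Online Hypergraph Sparsification}\label{alg:main}
  \textbf{Input:} a hypergraph stream and parameters $\eps,\delta$.\\
  \textbf{Initialization:} $\eta:=\delta/\eps$, $c:=C\eps^{-2}\log n$, and $L_0:=\eta I$.\\
  \textbf{For} each arriving hyperedge $e_i$ with weight $w_i$:
  \begin{enumerate}
    \item Find $u_i,v_i\in e_i$ maximizing $R_{L_{i-1}}(u_i,v_i)$, and let $r_i$ be the maximum.
    \item Set $L_i:=L_{i-1}+w_i b_{u_iv_i}b_{u_iv_i}^\top$.
    \item Independently with probability $p_i:=\min(1,cw_ir_i)$, add $e_i$ to $\tilde H$ with weight $w_i/p_i$.
  \end{enumerate}
\end{algorithm}

The algorithm stores only the current hyperedge and the matrix $L_i^{-1}$, which it updates by the Sherman--Morrison formula. It therefore uses $O(n^2)$ words, and $O(n^2)$ arithmetic operations per hyperedge.
The probabilities $p_i$ are determined by the stream. The proof of correctness uses only the following two properties.

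\begin{proposition}[Energy Comparison]\label{prop:comparison}
  The positive definite matrix $L:=L_m$ satisfies:
  \begin{enumerate}
    \item[(i)] $z^\top Lz\le Q_H^\eta(z)$ for all $z$;
    \item[(ii)] $(w_i/p_i)R_L(u,v)\le1/c$ whenever $p_i<1$ and $u,v\in e_i$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Part (i) holds because $\ip{b_{u_iv_i},z}^2\le Q_{e_i}(z)$, and part (ii) because $R_L(u,v)\le R_{L_{i-1}}(u,v)\le r_i$.
\end{proof}

\section{Analyzing the Success Probability}
The main technical result is a statement about random signs. It is proved from scratch in Appendix~\ref{app:proof}.

\begin{lemma}[Signed Sum Bound]\label{lem:signs}
  Let $n\ge2$, let $c>0$, and let $\cA$ be a nonempty set of at most $n^2$ unit vectors in $\R^n$. For $i=1,\dots,k$, let
  \[
    f_i(x):=\max_{a\in\cA}\gamma_{i,a}\ip{a,x}^2, \qquad\text{where } 0\le\gamma_{i,a}\le1/c .
  \]
  If $\sigma$ is uniform on $\{\pm1\}^k$, then with probability at least $1-n^{-4}$,
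  \[
    \sum_i\sigma_if_i(x)\le300\sqrt{\frac{\log n}{c}}\,\Bigl(\norm{x}_2^2+\sum_if_i(x)\Bigr)\qquad\forall x\in\R^n.
  \]
\end{lemma}

\subsection{High Probability Guarantee from Lemma~\ref{lem:signs}}

\begin{lemma}[Success probability]\label{lem:success}
  Suppose that $L\succ0$ and $p_1,\dots,p_m\in(0,1]$ have the two properties in Proposition~\ref{prop:comparison}, with $c\ge C\eps^{-2}\log n$.
  Let $\tilde H$ contain each $e_i$ independently with probability $p_i$, with weight $w_i/p_i$.
  Then $\tilde H$ is an $(\eps,\delta)$-spectral sparsifier of $H$ with probability at least $1-1/(2n)$.
\end{lemma}

\begin{proof}
  Change variables to $x=L^{1/2}z$, so that $\norm{x}_2^2\le Q_H^\eta(z)$ by (i).
  Let $\cA$ consist of the unit vectors $a_{uv}:=L^{-1/2}b_{uv}/\sqrt{R_L(u,v)}$ for $u\ne v$.
  When $p_i<1$, property (ii) shows that
  \[
    f_i(x):=\frac{w_i}{p_i}Q_{e_i}(z)=\max_{u\ne v\in e_i}\frac{w_i}{p_i}R_L(u,v)\ip{a_{uv},x}^2
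  \]
  has the form required in Lemma~\ref{lem:signs}.

  Let $\hat H$ be an independent copy of $\tilde H$, and condition on the set $J$ of indices sampled by exactly one of them.
  Then $Q_{\tilde H}(z)-Q_{\hat H}(z)=\sum_{i\in J}\sigma_if_i(x)$ with independent uniform signs, and $\sum_{i\in J}f_i(x)\le Q_{\tilde H}(z)+Q_{\hat H}(z)$.
  By Lemma~\ref{lem:signs} for $\sigma$ and for $-\sigma$, with probability at least $1-2n^{-4}$,
  \begin{equation}\label{eq:ghost}
    \abs{Q_{\tilde H}(z)-Q_{\hat H}(z)}\le\frac{\eps}{9}\bigl(Q_H^\eta(z)+Q_{\tilde H}(z)+Q_{\hat H}(z)\bigr)\qquad\forall z.
  \end{equation}

  Now fix an outcome $\tilde H$ that is not a sparsifier, and a point $z$ with $Q_H^\eta(z)=1$ and $\abs{Q_{\tilde H}(z)-Q_H(z)}>\eps$.
  Since $f_i(x)\le\norm{x}_2^2/c\le1/c$, the variance of $Q_{\hat H}(z)$ is at most $\sum_{i:p_i<1}p_if_i(x)^2\le Q_H(z)/c\le1/c$.
  By Chebyshev's inequality, $\abs{Q_{\hat H}(z)-Q_H(z)}\le\eps/2$ with probability at least $1/2$.
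  In that case $Q_{\hat H}(z)\le3/2$, and the left side $\Delta$ of~\eqref{eq:ghost} exceeds $\eps/2$.
  The right side is then at most $\eps(4+\Delta)/9<\Delta$, so~\eqref{eq:ghost} fails.
  Hence $\tilde H$ fails to be a sparsifier with probability at most $2\cdot2n^{-4}\le1/(2n)$.
\end{proof}

\section{Bounding the Sample Size}
We follow the potential $\Phi_i:=\log\det L_i$.

\begin{proposition}[Potential Increase]\label{prop:potential}
  For every $i$, we have $p_i\le2c\,(\Phi_i-\Phi_{i-1})$.
\end{proposition}
\begin{proof}
  By the matrix determinant lemma, $\Phi_i-\Phi_{i-1}=\log(1+w_ir_i)\ge\frac12\min(1,w_ir_i)\ge p_i/(2c)$.
\end{proof}

\begin{lemma}[Number of sampled edges]\label{lem:size}
  With probability at least $1-1/(2n)$, Algorithm~\ref{alg:main} samples at most $4cn\log(1+2W/\eta n)+2\log(2n)$ hyperedges.
\end{lemma}
\begin{proof}
  Since $\tr L_m=\eta n+2W$, the AM--GM inequality for the eigenvalues gives
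  \[
    \sum_ip_i\le2c\log\det(L_m/\eta)\le2cn\log\Bigl(1+\frac{2W}{\eta n}\Bigr).
  \]
  Now apply Proposition~\ref{prop:chernoff}.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.}
If $W\ge\delta/4$, then $cn\log(1+2W/\eta n)\gtrsim c\eps\gtrsim\log n$. The term $2\log(2n)$ is thus absorbed, and Lemmas~\ref{lem:success} and~\ref{lem:size} prove the theorem for Algorithm~\ref{alg:main} itself.

To cover every $W$ without knowing it, discard $e_i$ as long as $w_1+\dots+w_i\le\delta/4$, and run Algorithm~\ref{alg:main} on the rest of the stream with $\delta/2$ in place of $\delta$.
Since $Q_e(z)\le2\norm{z}_2^2$, the discarded hyperedges have energy at most $(\delta/2)\norm{z}_2^2$, so the error guarantee holds.
If $W\le\delta/4$ the output is empty, and otherwise the term $2\log(2n)$ is absorbed as before. \qed

\begin{remark}[The original algorithm]\label{rem:original}
  The algorithm of~\cite{STY23} spreads the weight $w_i$ over the pairs in $e_i$ so as to maximize $\log\det L_i$, and takes $r_i:=\max_{u,v\in e_i}R_{L_i}(u,v)$.
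  Proposition~\ref{prop:comparison} holds for the same reasons.
  By first-order optimality, only pairs of resistance $r_i$ receive weight. Hence $w_ir_i=\tr(I-L_i^{-1}L_{i-1})\le\Phi_i-\Phi_{i-1}$, using $1-\lambda\le-\log\lambda$ on the eigenvalues.
  So Proposition~\ref{prop:potential} holds too, and both lemmas above apply to that algorithm.
\end{remark}

\paragraph{Proof of Corollary~\ref{cor:eps}.}
Take $\delta:=\eps W_{\min}/n^2$.
Adding a constant to $z$ on a connected component of $H$ changes neither $Q_H$ nor $Q_{\tilde H}$, so we may assume that $z$ sums to zero on each component.
On a component, the difference $\rho$ between the largest and smallest entries of $z$ is then at least every $\abs{z(u)}$.
These two entries are joined by a path of fewer than $n$ hyperedges, whose energy is at least $W_{\min}\rho^2/n$ by Cauchy--Schwarz.
Thus $Q_H(z)\ge W_{\min}\norm{z}_2^2/n^2$, and an $(\eps,\delta)$-spectral sparsifier is a $2\eps$-spectral sparsifier. Halving $\eps$ gives the online claim.

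Offline, we follow~\cite{Lee23} and spread all the weights over their pairs at once so as to maximize $\log\det L$, where $L$ is $\eta I$ plus the resulting Laplacian.
With $r_i:=\max_{u,v\in e_i}R_L(u,v)$, first-order optimality gives $\sum_iw_ir_i=\tr(I-\eta L^{-1})\le n$.
Apply Lemma~\ref{lem:success} and Proposition~\ref{prop:chernoff} with $p_i:=\min(1,cw_ir_i)$. \qed

\section{Conclusion}
We have proved the online sparsification theorem of~\cite{STY23} by elementary means, with a greedy algorithm and no dependence on the rank. Two questions remain.

\begin{question}
  Can the factor $\log n$ in Theorem~\ref{thm:main} be removed by a method other than independent sampling?
\end{question}

\begin{question}
  Does Algorithm~\ref{alg:main} remain correct when the stream may depend on its earlier decisions, as online row sampling does~\cite{GKPZZ26}?
\end{question}

\begin{thebibliography}{GKPZZ26}
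\bibitem[AAV18]{AAV18} A.~R. Asadi, E.~Abbe, and S.~Verd\'u. Chaining mutual information and tightening generalization bounds. arXiv:1806.03803, 2018.
\bibitem[BLM13]{BLM13} S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem[BST19]{BST19} N.~Bansal, O.~Svensson, and L.~Trevisan. New notions and constructions of sparsification for graphs and hypergraphs. In \emph{FOCS}, 2019.
\bibitem[CMP20]{CMP20} M.~B. Cohen, C.~Musco, and J.~Pachocki. Online row sampling. \emph{Theory of Computing}, 16, 2020.
\bibitem[CWXZ25]{CWXZ25} V.~Cohen-Addad, D.~P. Woodruff, S.~Xie, and S.~Zhou. Nearly space-optimal graph and hypergraph sparsification in insertion-only data streams. arXiv:2510.18180, 2025.
\bibitem[Eld20]{Eld20} R.~Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probability Theory and Related Fields}, 176, 2020.
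\bibitem[GKPZZ26]{GKPZZ26} G.~Goranci, R.~Kyng, M.~Probst Gutenberg, Y.~Zhao, and G.~Z\"ocklein. An online sparsification algorithm from the book. arXiv:2607.23098, 2026.
\bibitem[JLS23]{JLS23} A.~Jambulapati, Y.~P. Liu, and A.~Sidford. Chaining, group leverage score overestimates, and fast spectral hypergraph sparsification. In \emph{STOC}, 2023.
\bibitem[KKTY21]{KKTY21} M.~Kapralov, R.~Krauthgamer, J.~Tardos, and Y.~Yoshida. Spectral hypergraph sparsifiers of nearly linear size. In \emph{FOCS}, 2021.
\bibitem[KLP25]{KLP25} S.~Khanna, H.~Li, and A.~Putterman. Near-optimal linear sketches and fully-dynamic algorithms for hypergraph spectral sparsification. In \emph{STOC}, 2025.
\bibitem[Lee23]{Lee23} J.~R. Lee. Spectral hypergraph sparsification via chaining. In \emph{STOC}, 2023.
\bibitem[Liu25]{Liu25} J.~Liu. Simple and sharp generalization bounds via lifting. arXiv:2508.18682, 2025.
\bibitem[LZ26]{LZ26} C.~Liu and Y.~Zhang. Rank-independent spectral hypergraph sparsification via global-dictionary chaining. arXiv:2607.09074, July 2026.
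\bibitem[SS11]{SS11} D.~A. Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM Journal on Computing}, 40(6), 2011.
\bibitem[ST11]{ST11} D.~A. Spielman and S.-H. Teng. Spectral sparsification of graphs. \emph{SIAM Journal on Computing}, 40(4), 2011.
\bibitem[STY23]{STY23} T.~Soma, K.~C. Tung, and Y.~Yoshida. Online algorithms for spectral hypergraph sparsification. arXiv:2310.02643, 2023.
\bibitem[SY19]{SY19} T.~Soma and Y.~Yoshida. Spectral sparsification of hypergraphs. In \emph{SODA}, 2019.
\bibitem[Tal14]{Tal14} M.~Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes}. Springer, 2014.
\bibitem[Tao06]{Tao06} T.~Tao. Szemer\'edi's regularity lemma revisited. \emph{Contributions to Discrete Mathematics}, 1(1), 2006.
\bibitem[VC71]{VC71} V.~N. Vapnik and A.~Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. \emph{Theory of Probability and Its Applications}, 16(2), 1971.
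\bibitem[vH18]{vH18} R.~van Handel. Chaining, interpolation and convexity II: The contraction principle. \emph{Annals of Probability}, 46(3), 2018.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:signs}}\label{app:proof}
Let $\ell:=4\log n$. Let $B\subseteq\{\pm1\}^k$ be the set of sign vectors for which the claimed inequality fails at some $x$, and suppose for contradiction that $\abs B\ge e^{-\ell}2^k$.
For each $\sigma\in B$, pick such a point $X=X(\sigma)$, scaled so that $\norm{X}_2^2+\sum_if_i(X)=1$, and put $F:=(f_1(X),\dots,f_k(X))$.
From now on, $\sigma$ is uniform on $B$. By the choice of $X$,
\begin{equation}\label{eq:large}
  \E\ip{\sigma,F}>150\sqrt{\ell/c}.
\end{equation}

\subsection{Setting up the Partitions}
For a partition $\cP$ of $B$, let $\cP(\sigma)$ be the cell containing $\sigma$, and let $\E[\,\cdot\mid\cP]$ denote the average over that cell.
Define the \emph{information} and the \emph{mean square error} of $\cP$ by
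\[
  K(\cP):=\E\log\frac{2^k}{\abs{\cP(\sigma)}},\qquad M(\cP):=\E\norm[\big]{X-\E[X\mid\cP]}_2^2 .
\]
Start from $\cP_{-1}:=\{B\}$. For $h\ge0$, let $t_h:=8^h\ell$ and
\[
  \text{let $\cP_h$ minimize } K(\cP)+t_hM(\cP) \text{ over all refinements $\cP$ of } \cP_{h-1}.
\]
Write $K_h:=K(\cP_h)$, $M_h:=M(\cP_h)$, $X_h:=\E[X\mid\cP_h]$, and $F_h:=\E[F\mid\cP_h]$.
Comparing $\cP_h$ with $\cP_{h-1}$ gives
\begin{equation}\label{eq:step}
  K_h-K_{h-1}\le t_h(M_{h-1}-M_h).
\end{equation}
The sequence $M_h$ is nonincreasing, $M_{-1}\le1$, and $K_{-1}\le\ell$. In particular, $K_0\le2\ell$.

\begin{proposition}[Cells are subgaussian]\label{prop:subgaussian}
  For every $h\ge0$ and every unit vector $a$,
  \[
    \E\bigl[\exp\bigl(t_h\ip{a,X-X_h}^2/2\bigr)\bigm|\cP_h\bigr]\le e^2 .
  \]
  Consequently, $\E[\ip{a,X-X_h}^2\mid\cP_h]\le4/t_h$ and $M_h\le4n/t_h$.
\end{proposition}
\begin{proof}
  Fix a cell $D$ of $\cP_h$ and $s>0$. Let $S\subseteq D$ be the set on which $\ip{a,X-X_h}\ge s$, and suppose that $p:=\abs S/\abs D>0$. We have $p<1$, because $X-X_h$ has mean zero on $D$.
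  The mean of $X$ on $S$ is at distance at least $s$ from its mean on $D$.
  So splitting $D$ into $S$ and $D\setminus S$ lowers $M$ by at least $\Pr[D]\,ps^2$, while it raises $K$ by
  \[
    \Pr[D]\Bigl(p\log\frac1p+(1-p)\log\frac1{1-p}\Bigr)\le\Pr[D]\,p\log\frac ep .
  \]
  Minimality forces $t_hs^2\le\log(e/p)$, that is, $p\le e^{1-t_hs^2}$. The same holds for $-a$.
  Hence $Y:=t_h\ip{a,X-X_h}^2$ satisfies $\Pr[Y\ge y\mid D]\le2e^{1-y}$, and
  \[
    \E[e^{Y/2}\mid D]\le1+\int_0^\infty\tfrac12e^{y/2}\cdot2e^{1-y}\,dy=1+2e\le e^2 .
  \]
  The last two claims follow by Jensen's inequality and by summing over an orthonormal basis.
\end{proof}

Since $B$ is finite and $M_h\to0$, we have $X_h=X$, and therefore $F_h=F$, for all large $h$.
The bound $M_h\le4n/t_h$ also suggests that only about $\log n$ scales matter. To discount the later ones, put
\[
  \omega_h:=\min(1,n2^{-h}),\qquad s_h:=\omega_ht_h .
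\]
Then $s_0=\ell$, $s_{h+1}\ge4s_h$, and $\sum_h\omega_h\le\log_2n+3\le2\ell$. All sums over $h$ start at $h=0$.

\subsection{Bounding the Information}
\begin{proposition}\label{prop:information}
  We have $\sum_hK_{h+1}/s_h\le52$.
\end{proposition}
\begin{proof}
  Write $K_{h+1}$ as $K_0$ plus its increments, and use~\eqref{eq:step} together with $\sum_{j\ge h}1/s_j\le2/s_h$. This gives
  \[
    \sum_h\frac{K_{h+1}}{s_h}\le\frac{2K_0}{s_0}+16\sum_h\frac{M_h-M_{h+1}}{\omega_h}\le4+16\Bigl(M_0+\sum_h\frac{2^hM_h}{n}\Bigr),
  \]
  because $1/\omega_h\le1+2^h/n$. Finally, $M_0\le1$, and $M_h\le4n/t_h$ bounds the last sum by $16/(3\ell)\le2$.
\end{proof}

\subsection{Bounding the Variance}
We first treat the directions in $\cA$. The sum over scales is inside the maximum.

\begin{proposition}\label{prop:directions}
  We have $\E\max_{a\in\cA}\sum_hs_h\ip{a,X-X_h}^2\le36\ell$.
\end{proposition}
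\begin{proof}
  Fix $a$. Let $y_h:=\ip{a,X-X_h}$, $d_h:=y_h-y_{h+1}=\E[y_h\mid\cP_{h+1}]$, and $S_a:=\sum_hs_hd_h^2$.
  Summing the inequalities $s_hy_h^2\le2s_hd_h^2+\frac12s_{h+1}y_{h+1}^2$ gives $\sum_hs_hy_h^2\le4S_a$.
  By Proposition~\ref{prop:subgaussian} and two applications of Jensen's inequality,
  \[
    \E[e^{s_hd_h^2/2}\mid\cP_h]\le\E[e^{t_hy_h^2/2}\mid\cP_h]^{\omega_h}\le e^{2\omega_h}.
  \]
  As $d_h$ is constant on the cells of $\cP_{h+1}$, these bounds multiply to $\E e^{S_a/2}\le e^{4\ell}$. Therefore
  \[
    \E\max_aS_a\le2\log\sum_a\E e^{S_a/2}\le2\log(n^2e^{4\ell})=9\ell. \qedhere
  \]
\end{proof}

\begin{proposition}\label{prop:variance}
  We have $\sum_hs_h\E\norm{F-F_h}_2^2\le176\,\ell/c$.
\end{proposition}
\begin{proof}
  Let $a_i=a_i(\sigma)\in\cA$ attain the maximum in $f_i(X)$, with coefficient $\gamma\le1/c$. For every $x'$,
  \[
    f_i(X)-f_i(x')\le\gamma\bigl(\ip{a_i,X}^2-\ip{a_i,x'}^2\bigr)\le2\gamma\ip{a_i,X}\ip{a_i,X-x'},
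  \]
  and so $(f_i(X)-f_i(x'))_+^2\le\frac4cf_i(X)\ip{a_i,X-x'}^2$.
  Let $X':=X(\sigma')$, where $\sigma'$ is drawn uniformly from the cell $\cP_h(\sigma)$.
  Given the cell, $X$ and $X'$ are independent and identically distributed, so
  \[
    \E\norm{F-F_h}_2^2=\sum_i\E\bigl(f_i(X)-f_i(X')\bigr)_+^2\le\frac4c\,\E\sum_if_i(X)\Bigl(\ip{a_i,X-X_h}^2+\frac4{t_h}\Bigr).
  \]
  In the last step we averaged over $\sigma'$ with $\sigma$ fixed: $X'$ has mean $X_h$, and $\ip{a_i,X'}$ has variance at most $4/t_h$ by Proposition~\ref{prop:subgaussian}.
  Multiply by $s_h$ and sum over $h$. Since $a_i$ does not depend on $h$ and $\sum_if_i(X)\le1$,
  \[
    \sum_hs_h\E\norm{F-F_h}_2^2\le\frac4c\Bigl(\E\max_{a\in\cA}\sum_hs_h\ip{a,X-X_h}^2+4\sum_h\omega_h\Bigr)\le\frac4c(36\ell+8\ell). \qedhere
  \]
\end{proof}

\subsection{Conclusion}
If a random vector $G$ is constant on the cells of $\cP$, then Proposition~\ref{prop:level1} and Cauchy--Schwarz give
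\[
  \E\ip{\sigma,G}=\E\ip[\big]{\E[\sigma\mid\cP],G}\le\sqrt{2K(\cP)\,\E\norm{G}_2^2}.
\]
Apply this to each term of $F=F_0+\sum_h(F_{h+1}-F_h)$.
We have $\E\norm{F_0}_2^2\le\E\norm{F}_2^2\le1/c$, because $f_i(X)\le1/c$ and $\sum_if_i(X)\le1$. We also have $\E\norm{F_{h+1}-F_h}_2^2\le\E\norm{F-F_h}_2^2$.
By Cauchy--Schwarz and Propositions~\ref{prop:information} and~\ref{prop:variance},
\[
  \E\ip{\sigma,F}\le\sqrt{\frac{2K_0}{c}}+\Bigl(2\sum_h\frac{K_{h+1}}{s_h}\Bigr)^{1/2}\Bigl(\sum_hs_h\E\norm{F-F_h}_2^2\Bigr)^{1/2}\le(2+136)\sqrt{\ell/c}.
\]
This contradicts~\eqref{eq:large} and proves Lemma~\ref{lem:signs}. \qed

\section{The Chaining Functional of the Ball in the Maximum Norm}\label{app:example}
This appendix supports the comment on~\cite{LZ26} and plays no part in our proofs. We do not claim that the example is new.
For the Euclidean unit ball $B_2^d$, the quantity $\gamma_2(B_2^d,\norm{\cdot}_\infty)$ is the infimum of $\sup_{x\in B_2^d}\sum_h2^{h/2}\operatorname{dist}_\infty(x,T_h)$ over sets $T_h$ with $\abs{T_h}\le2^{2^h}$. (The variant defined by partitions is at least as large.)

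Let $q$ be a power of two, and split $d:=q\,16^q$ coordinates into $q$ blocks of size $16^q$.
In block $j\in\{1,\dots,q\}$, set $4^j$ uniformly random coordinates to $(q4^j)^{-1/2}$ and the others to zero. The result is a unit vector $x$.
Define $h$ by $2^h=q4^j$. Block $j$ has $\binom{16^q}{4^j}\ge4^{2^h}$ equally likely values, at mutual distance $2^{-h/2}$.
Hence $\operatorname{dist}_\infty(x,T_h)\ge2^{-h/2}/2$ with probability at least $1/2$.
Each of these $q$ values of $h$ contributes at least $1/4$ to the expected sum, so $\gamma_2(B_2^d,\norm{\cdot}_\infty)\ge q/4\gtrsim\log d$.
In contrast, $\E\norm{g}_\infty\lesssim\sqrt{\log d}$.

\end{document}
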